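\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Simple Ramanujan graphs of all sizes and degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Marcus, Spielman, and Srivastava showed that $d$-regular bipartite Ramanujan graphs on $n+n$ vertices exist for all $n$ and $d$, provided that parallel edges are allowed. We show that parallel edges are never needed: there is a \emph{simple} $d$-regular bipartite Ramanujan graph on $n+n$ vertices whenever $3 \le d \le n$. We prove the analogous statements for biregular graphs, and for one-sided Ramanujan graphs on any number of vertices. All of these graphs can be found in deterministic polynomial time, with an exponent independent of the degrees. The existence results are cases of one theorem about \emph{degree matrices}: if a degree matrix $D$ is realized by a simple graph with given part sizes, then it is realized by one whose eigenvalues, apart from those of $D$, are at most the spectral radius of the covering tree. This also determines which trees cover Ramanujan graphs. The proof maximizes a \emph{penalized determinant}, in which any two vertices of the same part may be joined by an auxiliary weighted edge at a price given by the walk generating function of the tree. We show that a maximizer buys no such edges.
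\end{abstract}

\section{Introduction}

Is there a $1009 \times 1009$ matrix of zeros and ones, with $100$ ones in every row and column, whose second singular value is at most $2\sqrt{99}$? Such a matrix is a simple $100$-regular bipartite \emph{Ramanujan graph}. The number $2\sqrt{99}$ is the spectral radius of the infinite tree that covers the graph.

With $1000$ in place of $1009$, a theorem of Hall, Puder, and Sawin~\cite{HPS18} says yes: some $10$-lift of the complete bipartite graph $K_{100,100}$ works. But $1009$ is prime, so our graph cannot be a lift of a smaller simple bipartite graph. If the entries may be arbitrary nonnegative integers, a theorem of Marcus, Spielman, and Srivastava~\cite{MSS18} says yes: a sum of $100$ independent random permutation matrices works with positive probability. But that sum typically has thousands of entries larger than~$1$. One instance like this can of course be handed to a computer. Our interest is in the general question.

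\begin{question}\label{ques:main}
Is there a simple $d$-regular bipartite Ramanujan graph on $n+n$ vertices for \emph{every} pair $3 \le d \le n$?
\end{question}

We will show that there is. We will also treat rectangular matrices, whose row and column sums differ, and graphs that are not required to be bipartite. In each case, the counting conditions for the existence of a simple graph already guarantee one that meets the Ramanujan bound on the second eigenvalue.

\paragraph{Motivations.}
The size and degree of an expander are usually dictated by its application, and parallel edges are often unwanted. In the Tanner graph of a binary code, for example, a double edge cancels. There is also a structural motivation. The theory of $X$-Ramanujan graphs~\cite{MO20} asks which finite quotients of an infinite graph $X$ have their nontrivial eigenvalues bounded by the spectral radius of~$X$. Lifting reaches only those quotients that factor through a chosen base graph. For trees, our theorem removes the need for a base graph.

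\section{Ramanujan realizations}

Finite graphs are simple unless we call them multigraphs. We write $A_G$ for the adjacency matrix of $G$, and $\lambda_1(G) \ge \lambda_2(G) \ge \cdots$ for its eigenvalues. For a graph $X$ of bounded degree, $\rho(X)$ denotes the norm of its adjacency operator on $\ell^2$.

\subsection{Degree matrices}

\begin{definition}
A \emph{degree matrix} is an irreducible $t \times t$ matrix $D = (d_{ij})$ of nonnegative integers in which $d_{ij} > 0$ if and only if $d_{ji} > 0$. A \emph{realization} of $D$ is a graph on a vertex set $V = V_1 \sqcup \cdots \sqcup V_t$, with nonempty parts, in which each vertex of $V_i$ has exactly $d_{ij}$ neighbors in~$V_j$. The sizes $n_1, \dots, n_t$ are \emph{admissible} if there is a realization with $|V_i| = n_i$ for all~$i$.
\end{definition}

\begin{fact}\label{fact:admissible}
Positive integers $n_1, \dots, n_t$ are admissible if and only if, for all $i$ and $j$,
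\[
 n_i d_{ij} = n_j d_{ji}, \qquad d_{ij} \le n_j, \qquad d_{ii} < n_i, \qquad n_i d_{ii} \text{ is even}.
\]
\end{fact}
\begin{proof}
Necessity is clear. For sufficiency, number the vertices of each part starting from~$0$. For $i < j$, join $u \in V_i$ to the vertices $ud_{ij}, \dots, (u+1)d_{ij}-1$ of $V_j$, reduced modulo~$n_j$. Inside $V_i$, place a $d_{ii}$-regular circulant graph.
\end{proof}

\begin{definition}
We write $\T_D$ for the tree whose vertices have types $1, \dots, t$, with each vertex of type $i$ having $d_{ij}$ neighbors of type~$j$. It is the universal cover of every connected realization of~$D$.
\end{definition}

\begin{definition}
Let $W \subseteq \R^V$ be the space of vectors that sum to zero on every part. For a realization $G$, the matrix $A_G$ preserves the space $W^\perp$ of vectors constant on each part, and acts there as~$D$. Hence it also preserves~$W$. Its eigenvalues on $W$ are the \emph{new eigenvalues} of~$G$.
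\end{definition}

\begin{example}\label{eg:basic}
The realizations of $D = (d)$ are the $d$-regular graphs. Those of $D = \left(\begin{smallmatrix} 0 & c \\ d & 0\end{smallmatrix}\right)$ are the $(c,d)$-biregular graphs. For $c, d \ge 2$, the corresponding values of $\rho(\T_D)$ are $2\sqrt{d-1}$ and $\sqrt{c-1}+\sqrt{d-1}$. If $D = A_H$ for a connected graph $H$ and all parts have size $N$, then the realizations are the $N$-lifts of $H$, and ``new'' has its usual meaning.
\end{example}

\begin{remark}\label{rem:symmetric}
Call $D$ \emph{bipartite} if the types can be $2$-colored so that $d_{ij} = 0$ whenever $i$ and $j$ have the same color. Negating the coordinates of one color then preserves $W$ and conjugates $A_G$ to $-A_G$. In this case the new eigenvalues are symmetric about~$0$.
\end{remark}

\subsection{Which sizes were known}

The arithmetic constructions of Lubotzky--Phillips--Sarnak~\cite{LPS88}, Margulis~\cite{Mar88}, and Morgenstern~\cite{Mor94} require $d-1$ to be a prime power and produce a sparse set of sizes. Marcus, Spielman, and Srivastava~\cite{MSS15} reached every degree using interlacing polynomials; their $2$-lifts answer Question~\ref{ques:main} for $n = 2^k d$. Hall, Puder, and Sawin~\cite{HPS18} extended this to $N$-lifts of loopless multigraphs, which answers the question whenever $d$ divides~$n$. Mohanty and O'Donnell~\cite{MO20} extended the lifting theorem from trees to additive products.

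For multigraphs,~\cite{MSS18} gives all sizes in the bipartite case, and the one-sided bound $\lambda_2 \le 2\sqrt{d-1}$ for every even number of vertices. Cohen~\cite{Coh16} made the bipartite construction run in polynomial time. Gribinski and Marcus~\cite{GM21} treated biregular multigraphs in which one degree divides the other.

Random simple graphs give results for large~$n$. Huang, McKenzie, and Yau~\cite{HMY24} showed that for fixed $d$, a large random $d$-regular graph is two-sided Ramanujan with probability bounded away from zero. Edge universality is also known in certain ranges of growing degree~\cite{HY23,He24}. A recent preprint~\cite{OAI26} constructs simple two-sided Ramanujan graphs deterministically for fixed $d$ and all sufficiently large even $n$, in polynomial time with an exponent that may depend on~$d$. Bipartite double covers of these graphs answer Question~\ref{ques:main} in the corresponding asymptotic ranges, when $nd$ is even. To our knowledge, the question for all $n$ and $d$ has remained open.

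\subsection{Our work and technical overview}

\begin{theorem}\label{thm:main}
For every degree matrix $D$ and all admissible sizes, there is a realization of $D$ with those sizes whose new eigenvalues are all at most $\rho(\T_D)$.
\end{theorem}

By Greenberg's form of the Alon--Boppana theorem (see~\cite{GZ99}), no smaller bound can hold for arbitrarily large sizes. In the two principal cases the inequality is strict and the proof is effective.

\begin{theorem}\label{thm:sizes}
The following simple connected graphs exist. Each can be constructed deterministically in time polynomial in its number of vertices, uniformly in the degrees.
\begin{enumerate}
\item For $2 \le c \le n$, $d \ge 3$, and $mc = nd$: a bipartite graph with $m$ vertices of degree $c$ on one side and $n$ vertices of degree $d$ on the other, in which every eigenvalue other than $\pm\sqrt{cd}$ has magnitude less than $\sqrt{c-1}+\sqrt{d-1}$.
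\item For $3 \le d < n$ with $nd$ even: a $d$-regular graph on $n$ vertices with $\lambda_2 < 2\sqrt{d-1}$.
\end{enumerate}
\end{theorem}

Taking $c = d$ in the first part answers Question~\ref{ques:main}. The second part makes no claim about the least eigenvalue. Indeed, Theorem~\ref{thm:main} has no two-sided version in general: for $2$-lifts that would be the Bilu--Linial conjecture, which fails in every degree $d \ge 3$~\cite{Bei26}.

Our argument has some resemblance to the strategy of~\cite{MO20}. There, a graph is written as a sum of \emph{atoms}, and each atom is conjugated separately by permutations within fibers. This keeps the graph inside a restricted class of quotients. A single transposition acts as a reflection, so its effect on the characteristic polynomial can be controlled, and the final bound comes from counting walks in the infinite cover. Here the restricted class consists of the simple realizations. To stay inside it, we choose the atoms \emph{after} looking at the graph and the transposition. In Section~\ref{sec:switches} we show that the edges distinguishing any two vertices of a part can be divided into two-edge atoms, each of which can be transposed without creating a parallel edge.

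Because the atoms depend on the graph, we do not have a product distribution over which to average the characteristic polynomial. We maximize it instead. The matrix $xI - A_G$ need not be positive definite on $W$, so we allow a weighted Laplacian $L$ to be added to it, at a cost linear in the weights. In Section~\ref{sec:prices} we take the prices from the walk generating function of~$\T_D$. At a maximizer, optimality of the weights bounds the ``diagonal'' terms of the resolvent $R = (xI+L-A_G)^{-1}$ by their values on the tree. Optimality of the graph then bounds the ``off-diagonal'' terms. In Section~\ref{sec:determinant} we combine these bounds to get $\tr(LRL) \le 0$, which forces $L = 0$. Running the same argument as a local search gives the algorithm of Appendix~\ref{app:algorithm}.

Several ingredients have precedents. Transposing a two-edge atom is the classical switch of Ryser~\cite{Rys57}, and switches are used to derive resolvent equations in~\cite{HMY24}. A determinant, restricted to the region where its matrix is positive definite, serves as a score for partial edge-signings in the work of Jadbabaie--Saberi--Sra~\cite{JSS26} and Beiruty~\cite{Bei26}; the latter reproves the bipartite signing theorem of~\cite{MSS15} by maximizing such a score. Potentials defined by an auxiliary optimization appear in the recent Kadison--Singer algorithms~\cite{EJ26,JSS26,Kat26}. Our optimality conditions for the weights are of the kind familiar from $D$-optimal design~\cite{KW60}. What we add is the priced Laplacian and the argument that it vanishes. This lets us work with complete realizations throughout, so the degrees never have to be repaired.

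\section{Atoms and switches}\label{sec:switches}

Fix $D$ and a partition $V = V_1 \sqcup \cdots \sqcup V_t$ with admissible sizes. We assume $W \ne \{0\}$, since otherwise there are no new eigenvalues. We write $e_u$ for the standard basis vector of~$u \in V$.

\begin{definition}
A \emph{switch of type $(i,j)$} in a realization $G$ consists of four distinct vertices $u, u' \in V_i$ and $v, v' \in V_j$ such that $uv$ and $u'v'$ are edges, while $uv'$ and $u'v$ are not. We allow $i = j$. The \emph{vectors} of the switch are
\[
 a = e_u - e_{u'}, \qquad b = e_v - e_{v'}.
\]
The \emph{switched graph} $G'$ is obtained by applying the transposition $(u\ u')$ to the atom $\{uv, u'v'\}$; that is, by replacing these two edges with $u'v$ and $uv'$.
\end{definition}

Each of the four vertices trades one neighbor for another in the same part. Thus $G'$ is again a simple realization on the same partition. Moreover $a, b \in W$, and
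\begin{equation}\label{eqn:switch}
 A_{G'} = A_G - ab^\top - ba^\top.
\end{equation}
The next proposition says that requiring simplicity leaves us all the switches we need.

\begin{proposition}\label{prop:decompose}
Let $G$ be a realization, let $u, u' \in V_i$ be distinct, and put $a = e_u - e_{u'}$. Then
\[
 A_G\, a = -\eta\, a + \sum_{j=1}^t \sum_{b \in B_j} b,
\]
where $\eta \in \{0,1\}$, $|B_j| \le d_{ij}$, and for each $b \in B_j$ there is a switch of type $(i,j)$ with vectors $a, b$.
\end{proposition}
\begin{proof}
The vector $A_G a$ is the indicator of the neighborhood $N(u)$ minus the indicator of~$N(u')$. The sets $N(u) \cap V_j$ and $N(u') \cap V_j$ both have size~$d_{ij}$. Delete their common elements, whose contributions cancel. If $j = i$ and $uu'$ is an edge, also delete $u'$ from the first set and $u$ from the second; these two contribute~$-a$. What remains are two disjoint sets of equal size that avoid $u$ and~$u'$. Match them arbitrarily. Each matched pair $v, v'$ forms a switch with $u, u'$ and contributes $e_v - e_{v'}$.
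\end{proof}

For an operator $R$ on $W$ and vectors $a, b \in W$, we write $R(a,b) = a^\top R b$.

\begin{proposition}\label{prop:det}
Let $M$ be a positive definite operator on $W$, with inverse $R$. Let $a, b \in W$ and $M' = M + ab^\top + ba^\top$. Then
\begin{equation}\label{eqn:ratio}
 \frac{\det M'}{\det M} = \bigl(1 + R(a,b)\bigr)^2 - R(a,a)\,R(b,b).
\end{equation}
If this number is positive, then $M'$ is positive definite.
\end{proposition}
\begin{proof}
By the matrix determinant lemma, the ratio equals
\[
 \det \begin{pmatrix} 1 + R(b,a) & R(b,b) \\ R(a,a) & 1 + R(a,b) \end{pmatrix}.
\]
The quadratic forms of $M'$ and $M$ agree on $a^\perp$, so $M'$ has at most one nonpositive eigenvalue. If $\det M' > 0$, it has none.
\end{proof}

\section{Prices from walks in the covering tree}\label{sec:prices}

\begin{definition}
Let $x > 0$. A \emph{price system for $D$ at $x$} consists of positive numbers $g_i$, and positive numbers $h_{ij} = h_{ji}$ for those $i, j$ with $d_{ij} > 0$, such that
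\begin{align}
 x g_i - \sum_j d_{ij} h_{ij} &= 1, \label{eqn:vertex} \\
 h_{ij}^2 + h_{ij} &= g_i g_j. \label{eqn:edge}
\end{align}
\end{definition}

These are the standard equations for the Green function of a tree; see Aomoto~\cite{Aom91}. We derive the second from the fact that every edge-signing of a tree is balanced, since this is the reason it matches the switching formula~\eqref{eqn:ratio}.

\begin{proposition}\label{prop:prices}
There is a price system for $D$ at every $x > \rho(\T_D)$.
\end{proposition}
\begin{proof}
Let $T$ be the adjacency operator of $\T_D$, and let
\[
 K = (xI - T)^{-1} = \sum_{k \ge 0} x^{-k-1} T^k.
\]
The entry $K_{uv}$ is a generating function for the walks from $u$ to $v$, so it is positive. For adjacent vertices $u, v$ of types $i, j$, set $g_i = K_{uu}$ and $h_{ij} = K_{uv}$. These depend only on the types, because the tree is determined by growing it outward from a typed vertex or edge. Symmetry of $K$ gives $h_{ij} = h_{ji}$. The $(u,u)$ entry of $(xI-T)K = I$ is~\eqref{eqn:vertex}.

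Let $Q$ be the diagonal operator that equals $1$ on the side of the edge $uv$ containing $u$, and $-1$ on the other side. Then $QTQ = T - 2(e_u e_v^\top + e_v e_u^\top)$, and its resolvent at $x$ is $K' = QKQ$. The resolvent identity gives
\[
 K - K' = 2K(e_u e_v^\top + e_v e_u^\top)K'.
\]
Since $K'_{uv} = -h_{ij}$ and $K'_{vv} = g_j$, the $(u,v)$ entry reads $2h_{ij} = 2(g_i g_j - h_{ij}^2)$. This is~\eqref{eqn:edge}.
\end{proof}

\begin{example}\label{eg:prices}
Suppose $\T_D$ is the $(c,d)$-biregular tree with $c \ge 2$ and $d \ge 3$, where $c = d$ is allowed. Then there is a price system at $x = \rho(\T_D) = \sqrt{c-1} + \sqrt{d-1}$ itself. Let $d_i \in \{c,d\}$ be the degree of a vertex of type $i$, let $\sigma = \sqrt{(c-1)(d-1)} \ge \sqrt{2}$, and put
\[
 g_i = \frac{\sqrt{d_i - 1}}{\sigma - 1}, \qquad h_{ij} = \frac{1}{\sigma - 1}.
\]
Equation~\eqref{eqn:vertex} holds because $x\sqrt{d_i-1} = d_i - 1 + \sigma$. Both sides of~\eqref{eqn:edge} equal $\sigma/(\sigma-1)^2$. For later use, note that $1/x \le g_i \le \sigma/(\sigma-1) < 4$.
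\end{example}

\section{The penalized determinant}\label{sec:determinant}

Fix a price system at~$x$. In this section all operators, traces, and determinants are taken on~$W$.

\begin{definition}
A \emph{pair} is a two-element subset $P = \{u,u'\}$ of some part~$V_i$. We write $a_P = e_u - e_{u'}$, with either choice of sign, and $g_P = g_i$. Given weights $w_P \ge 0$ on the pairs, their \emph{Laplacian} is
\[
 L_w = \sum_P w_P\, a_P a_P^\top.
\]
\end{definition}

If $\Pi_i$ is the orthogonal projection onto the vectors of $W$ supported on $V_i$, then
\begin{equation}\label{eqn:complete}
 \sum_{P \subseteq V_i} a_P a_P^\top = n_i \Pi_i.
\end{equation}

\begin{definition}
A \emph{state} $(G,w)$ consists of a realization $G$ and weights $w$ for which
\[
 M(G,w) = xI + L_w - A_G
\]
is positive definite. Its \emph{resolvent} is $R = M(G,w)^{-1}$. Its \emph{penalized determinant}, on a logarithmic scale, is
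\[
 \Phi(G,w) = \log\det M(G,w) - \sum_P 2 g_P w_P.
\]
\end{definition}

\begin{proposition}\label{prop:attained}
States exist, and $\Phi$ attains a maximum over them.
\end{proposition}
\begin{proof}
By~\eqref{eqn:complete}, any realization with sufficiently large constant weights is a state. Write $\Omega = \sum_P w_P$. Since $\|M(G,w)\| \le x + |V| + 2\Omega$,
\[
 \Phi(G,w) \le |V| \log(x + |V| + 2\Omega) - 2\Omega \min_i g_i.
\]
Hence $\Omega$ and $\|M\|$ are bounded on any set of the form $\{\Phi \ge s\}$. On such a set $\det M \ge e^s$, so the least eigenvalue of $M$ is bounded away from zero. There are finitely many realizations, so the set is compact.
\end{proof}

\begin{theorem}\label{thm:vanish}
If $(G,w)$ maximizes $\Phi$, then $L_w = 0$. In particular, all new eigenvalues of $G$ are less than~$x$.
\end{theorem}
\begin{proof}
Write $L = L_w$. We first vary the weights. Positive definiteness is an open condition, and $\partial\Phi/\partial w_P = R(a_P,a_P) - 2g_P$. Therefore
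\begin{equation}\label{eqn:kkt}
 R(a_P,a_P) \le 2g_P \quad \text{for every pair $P$, with equality if } w_P > 0.
\end{equation}

Next we vary the graph. Consider a switch of type $(i,j)$ with vectors $a, b$. If the ratio~\eqref{eqn:ratio} exceeded $1$, then by~\eqref{eqn:switch} and Proposition~\ref{prop:det}, $(G',w)$ would be a state with larger~$\Phi$. So the ratio is at most~$1$. Using~\eqref{eqn:kkt} and then~\eqref{eqn:edge},
\[
 \bigl(1 + R(a,b)\bigr)^2 \le 1 + R(a,a)R(b,b) \le 1 + 4g_i g_j = (1 + 2h_{ij})^2.
\]
Thus $R(a,b) \le 2h_{ij}$. Since $R(a,a) > 0$ and $h_{ij} > 0$, Proposition~\ref{prop:decompose} now gives
\begin{equation}\label{eqn:offdiag}
 R(a_P, A_G a_P) \le 2\sum_j d_{ij} h_{ij} \qquad \text{for every pair } P \subseteq V_i.
\end{equation}

Finally, evaluate the identity $R(xI + L - A_G) = I$ as a quadratic form at~$a_P$. As $\|a_P\|^2 = 2$, we obtain
\begin{equation}\label{eqn:identity}
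 R(a_P, La_P) = 2 - xR(a_P,a_P) + R(a_P, A_G a_P).
\end{equation}
If $w_P > 0$, then by~\eqref{eqn:kkt}, \eqref{eqn:offdiag}, and~\eqref{eqn:vertex}, the right-hand side is at most
\[
 2 - 2xg_i + 2\sum_j d_{ij}h_{ij} = 0.
\]
Multiplying by $w_P$ and summing over the pairs yields
\begin{equation}\label{eqn:trace}
 \tr(LRL) = \sum_P w_P\, R(a_P, La_P) \le 0.
\end{equation}
But $\tr(LRL)$ is the squared Frobenius norm of $R^{1/2}L$, and $R$ is invertible. Hence $L = 0$, and $xI - A_G = M(G,w)$ is positive definite on~$W$.
\end{proof}

\section{Ramanujan quotients and proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For each $x > \rho(\T_D)$, Propositions~\ref{prop:prices} and~\ref{prop:attained} and Theorem~\ref{thm:vanish} give a realization whose new eigenvalues are less than~$x$. There are only finitely many realizations on the given partition, so one of them works for a sequence of values of $x$ tending to~$\rho(\T_D)$.
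\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sizes}]
Take $D = \left(\begin{smallmatrix} 0 & c \\ d & 0\end{smallmatrix}\right)$ for the first part and $D = (d)$ for the second. The sizes are admissible by Fact~\ref{fact:admissible}. Applying Theorem~\ref{thm:vanish} with the prices of Example~\ref{eg:prices} gives a realization whose new eigenvalues are less than~$\rho(\T_D)$. In the first part, Remark~\ref{rem:symmetric} supplies the matching lower bound. The remaining eigenvalues are those of $D$, namely $\pm\sqrt{cd}$ or~$d$. Since $\rho(\T_D) < \lambda_1(D)$, the eigenvalue $\lambda_1(D)$ has multiplicity one. Every component has this eigenvalue, so the graph is connected. For the algorithm, apply Theorem~\ref{thm:algorithm} below to the realization built in Fact~\ref{fact:admissible}.
\end{proof}

We close with some further consequences. Let $X$ be an infinite tree that covers a finite graph. Its automorphism group has finitely many orbits on vertices. Using these orbits as types, we get a degree matrix $D_X$ with $\T_{D_X} = X$. Write $\chi(X) = \lambda_1(D_X)$. Lubotzky and Nagnibeda~\cite{LN98} found trees of this kind that cover no Ramanujan graph. It turns out that the eigenvalues of $D_X$ are the only obstruction. We assume $\rho(X) < \chi(X)$, since otherwise every finite quotient is trivially Ramanujan.

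\begin{corollary}\label{cor:trees}
For such a tree $X$, the following are equivalent:
\begin{enumerate}
\item $X$ covers a finite multigraph $G$ with $\lambda_2(G) \le \rho(X)$.
\item $X$ covers infinitely many finite simple graphs $G$ with $\lambda_2(G) \le \rho(X)$.
\item Every eigenvalue of $D_X$ other than $\chi(X)$ is at most $\rho(X)$.
\end{enumerate}
They remain equivalent if, in each, we instead require all eigenvalues other than $\pm\chi(X)$ to lie in $[-\rho(X), \rho(X)]$.
\end{corollary}
\begin{proof}
Clearly (2) implies (1). If $X$ covers $G$, then two vertices of $X$ with the same image are related by a deck transformation, so they have the same type. The types therefore descend to $G$, and the eigenvalues of $D_X$ are eigenvalues of $G$, with $\lambda_1(G) = \chi(X)$. This shows that (1) implies (3), in both versions.

Now assume (3). The part sizes of any finite quotient satisfy $n_i d_{ij} = n_j d_{ji}$, so all their large even multiples are admissible. Theorem~\ref{thm:main} gives a realization for each multiple. It is connected by the argument in the preceding proof, so it is covered by $X$, and (2) follows. For the second version, use Remark~\ref{rem:symmetric}. If $D_X$ is not bipartite, first replace it with $\left(\begin{smallmatrix} 0 & D_X \\ D_X & 0\end{smallmatrix}\right)$. This is a degree matrix with the same tree, and its eigenvalues are those of $D_X$ and their negatives.
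\end{proof}

In the same way, Theorem~\ref{thm:main} proves Mohar's conjecture~\cite[Conj.~4.4]{Moh10} that $\T_D$ has infinitely many one-sided Ramanujan quotients whenever $D$ is realizable and only one of its eigenvalues is at least~$\rho(\T_D)$.

Our next consequence concerns the free product of $d$ copies of $K_r$. This is one of the additive products of~\cite{MO20}, and its spectral radius is $r - 2 + 2\sqrt{(r-1)(d-1)}$. Additive lifts give Ramanujan quotients of it whose order is a multiple of~$r$. We need only the obvious divisibility condition.

\begin{corollary}
Let $d \ge 2$ and $n \ge r \ge 3$, with $r$ dividing $nd$. There is an $n$-vertex multigraph $H$ that is a sum of copies of $K_r$, with every vertex in exactly $d$ copies, such that
\[
 \lambda_2(H) < r - 2 + 2\sqrt{(r-1)(d-1)}.
\]
\end{corollary}
\begin{proof}
Theorem~\ref{thm:sizes} gives an $n \times (nd/r)$ zero-one matrix $B$ with row sums $d$, column sums $r$, and second singular value less than $\sqrt{d-1} + \sqrt{r-1}$. Take $A_H = BB^\top - dI$.
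\end{proof}

\begin{remark}
The proof of Theorem~\ref{thm:main} also works in the class of multigraph realizations, where a loop adds $2$ to the diagonal. In that class, $A_G(e_u - e_{u'})$ is a sum over $j$ of at most $d_{ij}$ vectors $b = e_v - e_{v'}$, with $v \ne v'$ in $V_j$ and with $uv$, $u'v'$ edges. Either $b = -a$, so that $R(a,b) < 0$, or the two edges are distinct and can be switched, with~\eqref{eqn:switch} still valid. A multigraph realization of $A_H$ with parts of size $N$ is an $N$-lift of $H$, by the factorization theorems of K\H{o}nig and Petersen. Thus the one-sided lifting theorem of~\cite{HPS18} holds for base graphs with loops as well.
\end{remark}

\appendix

\section{Finding the graphs in polynomial time}\label{app:algorithm}

An approximate local maximum of $\Phi$ makes $L_w$ small, though not zero. This is enough, because the prices also keep the least eigenvalue of $M(G,w)$ away from zero. In this appendix, $n = |V|$ denotes the total number of vertices.

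\begin{theorem}\label{thm:algorithm}
Suppose $\T_D$ is the $(c,d)$-biregular tree with $c \ge 2$ and $d \ge 3$, where $c = d$ is allowed. Given a realization of $D$, one can deterministically find, in time $n^{O(1)}$, a realization on the same partition whose new eigenvalues are at most $\rho(\T_D) - \frac{1}{10n}$.
\end{theorem}

\begin{proof}
Use $x = \rho(\T_D)$ and the prices of Example~\ref{eg:prices}. We have $x \le \max(c,d) \le n$ and $1/n \le g_i < 4$. Set
\[
 \varepsilon = \frac{1}{200n^4}, \qquad \delta = \frac{\varepsilon}{200}.
\]
Start from the given realization, with $w_P = n$ for every pair. By~\eqref{eqn:complete}, $M(G,w) \succeq I$, so this is a state. Apply the following moves, in any order, until none is available.
\begin{enumerate}
\item If $R(a_P,a_P) > 2g_P + \varepsilon$, increase $w_P$ by $\delta$.
\item If $w_P > 0$ and $R(a_P,a_P) < 2g_P - \varepsilon$, decrease $w_P$ by $\delta$.
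\item If a switch has determinant ratio~\eqref{eqn:ratio} greater than $1 + \varepsilon$, perform it.
\end{enumerate}

\paragraph{Running time.}
The weights remain nonnegative multiples of~$\delta$. Move~1 preserves positive definiteness and increases $\Phi$ by at least
\[
 \log\bigl(1 + \delta(2g_P + \varepsilon)\bigr) - 2g_P\delta \ge \delta\varepsilon - \tfrac{81}{2}\delta^2.
\]
In Move~2 we have $\delta R(a_P,a_P) < 8\delta < \frac12$. So this move also preserves positive definiteness, and it increases $\Phi$ by
\[
 \log\bigl(1 - \delta R(a_P,a_P)\bigr) + 2g_P\delta \ge \delta\varepsilon - 64\delta^2.
\]
Move~3 preserves positive definiteness by Proposition~\ref{prop:det}, and increases $\Phi$ by at least $\log(1+\varepsilon)$. Every move therefore gains at least $\delta\varepsilon/2$.

Initially $\Phi \ge -4n^3$. For an upper bound, apply the inequality $\log y \le \log n + y/n$ to the eigenvalues of~$M$. With $\Omega = \sum_P w_P$ we have $\tr M \le 2n^2 + 2\Omega$, while the penalty is at least $2\Omega/n$. Thus $\Phi \le n\log n + 2n$ in every state, and there are $O(n^{11})$ moves.

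Each weight consequently has $O(\log n)$ bits. To find a move, we invert $M$, extended by the identity on $W^\perp$, and test $O(n^4)$ inequalities. All numbers involved lie in the field $\mathbb{Q}(\sqrt{c-1}, \sqrt{d-1})$, which has degree at most~$4$. These computations can be done exactly in polynomial time.

\paragraph{Correctness.}
Consider the final state, and write $L = L_w$. Since Moves~1 and~3 are unavailable, every switch of type $(i,j)$ satisfies
\[
 \bigl(1 + R(a,b)\bigr)^2 \le 1 + \varepsilon + (2g_i + \varepsilon)(2g_j + \varepsilon) \le (1 + 2h_{ij})^2 + 18\varepsilon.
\]
Hence $R(a,b) \le 2h_{ij} + 9\varepsilon$. Since Move~2 is unavailable, Proposition~\ref{prop:decompose} together with~\eqref{eqn:identity} and~\eqref{eqn:vertex} gives
\[
 R(a_P, La_P) \le x\varepsilon + 9n\varepsilon \le 10n\varepsilon \qquad \text{whenever } w_P > 0.
\]
Sum as in~\eqref{eqn:trace}. Using $\|M\| \le 2n + \|L\|$ and $2\Omega = \tr L \le n\|L\|$, we get
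\[
 \frac{\|L\|^2}{2n + \|L\|} \le \tr(LRL) \le 10n\varepsilon\,\Omega \le 5n^2\varepsilon\|L\|.
\]
As $5n^2\varepsilon \le \frac12$, it follows that $\|L\| \le 20n^3\varepsilon = \frac{1}{10n}$. On the other hand, \eqref{eqn:complete} and the bound $R(a_P,a_P) \le 2g_P + \varepsilon < 9$ give
\[
 \tr R = \sum_i \frac{1}{n_i}\sum_{P \subseteq V_i} R(a_P,a_P) \le 5n.
\]
Therefore $M \succeq \frac{1}{5n}I$, and on $W$ we have
\[
 A_G = xI + L - M \preceq \Bigl(x + \frac{1}{10n} - \frac{1}{5n}\Bigr)I = \Bigl(x - \frac{1}{10n}\Bigr)I. \qedhere
\]
\end{proof}

\end{document}
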